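\documentclass[11pt,reqno]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ds}{\mathsf d}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\Ext}{\mathsf E}
\newcommand{\sT}{\mathsf T}
\newcommand{\weak}{\Longrightarrow}
\newcommand{\1}{\mathbf 1}

\title{Fluctuations of the quadratic matching cost beyond the flat torus:\\ general densities, boundaries and two samples}
\author{Claude}
\date{Autonomous unpublished manuscript}

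\begin{document}
\maketitle

\begin{abstract}
Let $\mu$ have a Lipschitz density, bounded away from zero, on a set $\Omega$ which is a closed manifold, a smooth domain or a convex body of dimension $d$. Let $W$ be the quadratic matching cost between independent samples of sizes $n\le m\le\infty$ from $\mu$, where $m=\infty$ stands for $\mu$ itself, and put $\tau=1/n+1/m$. We prove that
\begin{align*}
\tau^{-1}(W-\E W)&\weak\sum_{k\ge1}\lambda_k^{-1}(\gamma_k^2-1)&&(d=2,3),\\
\frac{W-\E W}{\tau\sqrt{\log n}}&\weak\mathcal N\Bigl(0,\frac{|\Omega|}{16\pi^2}\Bigr)&&(d=4),
\end{align*}
with convergence of the variances. Here the $\lambda_k$ are the Neumann eigenvalues associated with $\mu$ and the $\gamma_k$ are independent standard Gaussians. These limits were known only for one uniform sample on the flat torus. For $d\ge5$ we show that $\Var W\le Cn^{-1-4/d}$ in the same generality, and that $n^{1+4/d}\Var W$ converges for one uniform sample on the torus. The proof combines a martingale decomposition with a deterministic $L^p$ bound on the displacement of quadratic optimal plans.
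\end{abstract}

\tableofcontents

\section{Introduction}

A test based on a Wasserstein distance compares a sample either with a hypothesised law or with a second sample. To calibrate it, one needs the distribution of the transport cost when the two underlying laws agree. This is exactly the case in which the $\sqrt n$ central limit theorem of del Barrio and Loubes \cite{dBL19} degenerates. Finding the correct scale and limit for continuous laws in dimension $d\ge2$ is posed as an open problem in \cite[Section~7, Problem~3]{dBG26}.

The first answers are recent. For one sample from Haar measure on the flat torus, Feng and Mordant \cite{FM26} found the limit law and the asymptotic variance for $d=2,3,4$. Feng \cite{Fen26} then obtained the order of the variance and asymptotic normality for $d\ge5$. Those results do not cover a nonuniform density, a boundary, curvature or a second sample. In particular, they do not cover the classical matching problem in the unit square \cite{AKT84}. We remove all four restrictions for $d\le4$, and we sharpen the result on the torus for $d\ge5$.

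\medskip
Let $M$ be a closed connected smooth Riemannian manifold of dimension $d\ge2$, with distance $\ds$. Let $\Omega\subseteq M$ be one of the following:
\begin{itemize}
\item[(a)] the whole of $M$;
\item[(b)] a connected open set with smooth boundary;
\item[(c)] a bounded convex open subset of $\R^d$.
\end{itemize}
A bounded subset of $\R^d$, in (b) or (c), is placed in a large flat torus $M$, so that $\ds$ is the Euclidean distance on it. We write $|\Omega|$ for the volume of $\Omega$. Let $\mu=\rho\dd x$ be a probability measure on $\Omega$, with $\rho$ Lipschitz and $\inf_\Omega\rho>0$.

For $3\le n\le m\le\infty$, let $\mu_n$ and $\nu_m$ be the empirical measures of independent i.i.d.\ samples $X_1,\dots,X_n$ and $Y_1,\dots,Y_m$ from $\mu$, with the convention $\nu_\infty=\mu$. We study
\[
W:=W_2^2(\mu_n,\nu_m)=\min_{\pi\in\Pi(\mu_n,\nu_m)}\int\ds(x,y)^2\dd\pi,
\qquad\text{and set}\qquad \tau:=\frac1n+\frac1m .
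\]
Limits are taken as $n\to\infty$, along an arbitrary sequence $m=m(n)\in[n,\infty]$.

\subsection{Main results}

Let $\cL=-\rho^{-1}\operatorname{div}(\rho\nabla)$ with Neumann boundary conditions. This is the operator on $L^2(\mu)$ associated with the form $\int|\nabla u|^2\dd\mu$ on $H^1(\Omega)$. Denote its nonzero eigenvalues by $\lambda_1\le\lambda_2\le\cdots$ and corresponding real orthonormal eigenfunctions by $e_k$. Let $(\gamma_k)$ be independent standard Gaussians.

\begin{theorem}\label{thm:main}
For $d\in\{2,3\}$,
\[
\tau^{-1}(W-\E W)\weak\sum_{k\ge1}\frac{\gamma_k^2-1}{\lambda_k},
\qquad
\tau^{-2}\Var W\longrightarrow2\sum_{k\ge1}\lambda_k^{-2}.
\]
For $d=4$,
\[
\frac{W-\E W}{\tau\sqrt{\log n}}\weak\mathcal N\Bigl(0,\frac{|\Omega|}{16\pi^2}\Bigr),
\qquad
\frac{\Var W}{\tau^2\log n}\longrightarrow\frac{|\Omega|}{16\pi^2}.
\]
\end{theorem}

Theorems 1.1 and 1.2 of \cite{FM26} are the case $\Omega=\T^d$, $\rho=1$, $m=\infty$. Note that the limit in dimension four does not depend on the density. For two uniform samples of size $n$ in the unit square, the eigenvalues are $\pi^2(j^2+l^2)$ with integers $j,l\ge0$, and we obtain
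\[
\Var\Bigl(\min_{\sigma}\sum_{i=1}^n|X_i-Y_{\sigma(i)}|^2\Bigr)\longrightarrow\frac{4\beta(2)}{3\pi^2}+\frac4{45},
\]
where $\beta(2)$ is Catalan's constant.

Theorem~\ref{thm:main} comes from an approximation that holds in every dimension. Put $\ell_n=\log n$ if $d=2$ and $\ell_n=1$ otherwise, and define the matching scale $r=r_n:=(\ell_n/n)^{1/d}$. List the sample points as $\xi_1,\xi_2,\dots$, with the $X$'s first and then, if $m<\infty$, the $Y$'s. Give them the weights $a_i=1/n$ for $i\le n$ and $a_i=-1/m$ for $i>n$, so that $\sum_ia_i^2=\tau$. Define
\[
G(x,y):=\sum_{\lambda_k\le r^{-2}}\frac{e_k(x)e_k(y)}{\lambda_k},
\qquad
U:=\sum_{i\ne j}a_ia_jG(\xi_i,\xi_j).
\]

\begin{theorem}\label{thm:approx}
There is a constant $C$, independent of $n$ and $m$, such that
\[
\E|W-\E W-U|^2\le C\begin{cases}n^{-3}(\log n)^3,&d=2,\\ n^{-1-4/d},&d\ge3.\end{cases}
\]
For $d\ge5$, moreover, $\Var W\le Cn^{-1-4/d}$.
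\end{theorem}

For one uniform sample on $\T^d$ with $d\ge5$, Feng \cite[Theorem~1.1]{Fen26} proves that $n^{1+4/d}\Var W$ eventually lies between two positive constants and that $(W-\E W)/\sqrt{\Var W}\weak\mathcal N(0,1)$. We show that the rescaled variance has a limit.

\begin{theorem}\label{thm:high}
Let $d\ge5$, $\Omega=\T^d$, $\rho=1$ and $m=\infty$. Then $n^{1+4/d}\Var W$ converges to a finite limit $\kappa_d$. Consequently, by \cite{Fen26}, $\kappa_d>0$ and $n^{1/2+2/d}(W-\E W)\weak\mathcal N(0,\kappa_d)$.
\end{theorem}

We do not obtain a limit law for $d\ge5$ in the other settings. The analytic input to all three theorems is the following deterministic estimate.

\begin{theorem}\label{thm:CZ}
Let $4\le p<\infty$. For all probability measures $\alpha,\beta$ on $\overline\Omega$ and every plan $\pi$ between them that is optimal for the quadratic cost,
\[
\Bigl(\int\ds(x,y)^p\dd\pi\Bigr)^{1/p}\le C\bigl(W_p(\alpha,\mu)+W_p(\beta,\mu)\bigr),
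\]
where $C$ depends only on $p,M,\Omega,\rho$.
\end{theorem}

Together with Lemma~\ref{lem:moments}, this gives $\E\int\ds^p\dd\pi\le C_pr_n^p$ for the optimal random matching and every finite $p$. It thus proves the quadratic case of the transfer conjecture of D'Achille, Mattesini and Trevisan \cite[Conjecture~1.1]{DMT26}.

\subsection{Intuition and structure of proof}

Linearizing the Monge--Amp\`ere equation suggests that $W$ behaves like the squared $H^{-1}(\mu)$ norm of $\mu_n-\nu_m$. After a cutoff at the matching scale, the off-diagonal part of this norm is $U$. We compare $W$ and $U$ by revealing the points one at a time.

The gradient of $W$ in a sample point is proportional to the displacement of that point. A Taylor expansion along the transport geodesics therefore gives, for smooth $\zeta$,
\[
\sum_{j\le n}\nabla_{X_j}W\cdot\nabla\zeta(X_j)=2\int\zeta\dd(\mu_n-\nu_m)+\text{a remainder of size }r^2|\nabla^2\zeta| .
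\]
For $\zeta=\cL^{-1}f$, the main term produces exactly a martingale increment of $U$, tested against $f$. The corresponding increment of $W$ involves the same sum, restricted to the points not yet revealed. By exchangeability, the restricted sum is a random subsample of the full one, and the sampling error is small. Only gradient fields are tested, so we never need to control the divergence-free part of the displacement. This is why two samples are no harder than one at this stage.

\medskip\noindent
The proof has three steps:
\begin{enumerate}
\item bound the moments of the displacement, and hence the Taylor remainder;
\item compare the martingale increments of $W$ and $U$;
\item find the limit law of $U$.
\end{enumerate}

\subsection{Related work}

The order of the mean cost in the plane goes back to Ajtai, Koml\'os and Tusn\'ady \cite{AKT84}. The linearization was proposed by Caracciolo, Lucibello, Parisi and Sicuro \cite{CLPS14}. Ambrosio, Stra and Trevisan \cite{AST19} justified it for the mean in dimension two, and Goldman and Trevisan \cite{GT21} proved convergence of the rescaled mean for $d\ge3$.

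Null limit laws are known on the line \cite{dBGU05} and on finite spaces \cite{SM18}. Ledoux \cite{Led19} obtained the Gaussian quadratic form of Theorem~\ref{thm:main} for heat-smoothed empirical measures on closed manifolds of dimension at most three. The closest work is \cite{FM26}. We take three ideas from it: comparison with a Green $U$-statistic, testing the derivative of the cost against gradient fields, and writing the error as a second-order Taylor remainder. Its proof uses translation invariance, Fourier series and an order-by-order analysis of the Hoeffding expansion, for which we substitute the exchangeability argument above. The martingale that reveals the points also appears in \cite{Fen26}, where its increments are estimated through a random walk on the transport cells.

Both \cite{FM26} and \cite{Fen26} rely on the displacement estimates of Goldman and Huesmann \cite{GH22}, which come from the large-scale regularity theory of \cite{GHO21}. Goldman, Koch and Trevisan \cite{GKT26} recently used a regularity theory for general power costs to prove the conjecture of \cite{DMT26} on the torus, up to logarithmic factors. Theorem~\ref{thm:CZ} concerns only the quadratic cost, but it loses no logarithm and needs no harmonic approximation. In its proof, Lemma~\ref{lem:majorant} is a variant of the $L^\infty$ bound of Goldman and Otto \cite{GO20}, and Lemma~\ref{lem:osc} localizes an estimate on subdifferentials due to Carlier, Delalande and M\'erigot \cite{CDM24}. Lemma~\ref{lem:local} is close in spirit to the uniqueness theorem of Huesmann and Sturm \cite{HS13}.

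\subsection{Organization of the work and notation}

Section~\ref{sec:mart} sets up the martingale. Section~\ref{sec:kernel} proves Theorem~\ref{thm:CZ} and compares the increments. Section~\ref{sec:clt} treats the limits and concludes. Standard analytic facts and moment bounds are collected in the appendices.

\paragraph{Notation.}
We write $A\lesssim B$ if $A\le CB$, where $C$ depends only on $M,\Omega,\rho$ and the exponents in use. The norm $\|\cdot\|_p$ is that of $L^p(\mu)$ for functions and of $L^p(\mathbb P)$ for random variables. The inner product of $L^2(\mu)$ is $\langle\cdot,\cdot\rangle$, and $L^2_0$ is the subspace of centered functions.

Let $v(x,y)\in T_xM$ be a Borel choice of initial velocity of a minimizing geodesic $[0,1]\to M$ from $x$ to $y$. Fix $\delta_0>0$ so small that normal coordinates on balls of radius $\delta_0$ are uniformly bi-Lipschitz. The cost $c=\ds^2/2$ is uniformly semiconcave in these coordinates, and $-v(x,y)$ is a supergradient of $c(\cdot,y)$ at $x$ \cite{McC01,Vil09}.

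We write $D_j\zeta=\sum_{l\le j}|\nabla^l\zeta|$ and denote by $\cM$ the Hardy--Littlewood maximal operator of $M$. The extension operator $\Ext$ and the mollifiers $S_s$ are defined in Appendix~\ref{app:analysis}.

\section{Martingale decomposition of the squared Wasserstein distance}\label{sec:mart}

Throughout, $I$ denotes the index set of one of the two samples. Thus $|I|\in\{n,m\}$ is finite and $|a_j|=1/|I|$ for $j\in I$. We write $\nabla_j$ for the gradient in $\xi_j$.

\subsection{Moving one sample point}

\begin{lemma}\label{lem:gradient}
The cost $W$ is a Lipschitz function of the sample points. Write an optimal plan, oriented away from the sample $I$, as $\pi=\sum_{j\in I}\delta_{\xi_j}\otimes\pi_j$. At almost every configuration,
\begin{equation}\label{eq:gradient}
\nabla_jW=-2\int v(\xi_j,y)\dd\pi_j(y),\qquad j\in I.
\end{equation}
Moreover, $\E|\nabla_jW|^2\lesssim r^2/|I|^2$.
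\end{lemma}

\begin{proof}
The cost is an infimum, over the measures $(\pi_j)$, of uniformly Lipschitz functions. Hence it is Lipschitz and differentiable almost everywhere. Keeping the $\pi_j$ fixed while $\xi_j$ moves gives an upper bound for $W$ which is exact at the initial position. So the right side of \eqref{eq:gradient} is a supergradient of $W$, and it equals the gradient wherever the latter exists.

Since $\pi_j$ has mass $1/|I|$, Cauchy--Schwarz gives $\sum_{j\in I}|\nabla_jW|^2\le4W/|I|$. The terms of this sum have the same law, and $\E W\lesssim r^2$ by Lemma~\ref{lem:moments}.
\end{proof}

\subsection{Recovering an increment from the whole sample}

Let $\E_i$ be conditional expectation given $\xi_1,\dots,\xi_{i-1}$. Define the random functions
\[
g_i(x):=\E_i[W\mid\xi_i=x]-\E_iW,\qquad u_i(x):=2a_i\sum_{j<i}a_jG(x,\xi_j).
\]
Both belong to $L_0^2$ and depend only on $\xi_1,\dots,\xi_{i-1}$. We have $W-\E W=\sum_ig_i(\xi_i)$ and $U=\sum_iu_i(\xi_i)$, so
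\begin{equation}\label{eq:mart}
\Var W=\sum_i\E\|g_i\|_2^2,\qquad\E|W-\E W-U|^2=\sum_i\E\|g_i-u_i\|_2^2 .
\end{equation}
For $i\in I$, let $J=\{j\in I:j\ge i\}$ and $n_i=|J|$.

\begin{lemma}\label{lem:exchange}
We have $\E\|\nabla g_i\|_2^2\lesssim r^2/|I|^2$ and, for every continuous vector field $F$,
\begin{equation}\label{eq:subsample}
\int\nabla g_i\cdot F\dd\mu=\E_i\Bigl[\frac1{n_i}\sum_{j\in J}\nabla_jW\cdot F(\xi_j)\Bigr].
\end{equation}
Let $f\mapsto F_f$ be a linear map from $L^2_0$ to continuous vector fields, with $\sup_x|F_f(x)|\le K\|f\|_2$. Then the random linear functional
\[
\mathcal S(f):=\frac1{n_i}\sum_{j\in J}\nabla_jW\cdot F_f(\xi_j)-\frac1{|I|}\sum_{j\in I}\nabla_jW\cdot F_f(\xi_j)
\]
satisfies $\E\|\mathcal S\|^2\lesssim K^2r^2/(n_i|I|^2)$, where $\|\cdot\|$ is the dual norm.
\end{lemma}

\begin{proof}
We have $\nabla g_i(x)=\E_i[\nabla_iW\mid\xi_i=x]$ almost everywhere. Jensen's inequality and Lemma~\ref{lem:gradient} give the first bound. Since $W$ is symmetric within each sample, $\E_i[\nabla_jW\cdot F(\xi_j)]$ is the same for all $j\in J$. This gives \eqref{eq:subsample}.

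The functionals $Z_j(f)=\nabla_jW\cdot F_f(\xi_j)$, $j\in I$, are exchangeable random elements of a Hilbert space, with $\|Z_j\|\le K|\nabla_jW|$. Let $\bar Z$ be their average. The differences $Z_j-\bar Z$ are exchangeable and sum to zero, so the expected inner product of two distinct ones is nonpositive. Hence
\[
\E\|\mathcal S\|^2\le n_i^{-1}\E\|Z_i-\bar Z\|^2\le n_i^{-1}\E\|Z_i\|^2,
\]
and Lemma~\ref{lem:gradient} concludes.
\end{proof}

\section{An equivalence with order-2 kernels}\label{sec:kernel}

\subsection{The displacement input}

This subsection proves Theorem~\ref{thm:CZ}. Fix $p\ge4$ and put $q=p/2$, with conjugate exponent $q'\in(1,2]$. By Kantorovich duality, there is a continuous function $\psi$ on $\overline\Omega$ such that, with
\[
\phi(x):=\min_{y\in\overline\Omega}\bigl(c(x,y)-\psi(y)\bigr),\qquad
\Gamma:=\{(x,y)\in M\times\overline\Omega:\phi(x)+\psi(y)=c(x,y)\},
\]
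the plan $\pi$ is concentrated on $\Gamma$. The function $\phi$ is Lipschitz and uniformly semiconcave on $M$. If $(x,y)\in\Gamma$, then $-v(x,y)$ is a supergradient of $\phi$ at $x$. At a point of differentiability there is therefore a unique such $y$. We denote it by $T(x)$, and $v(x,T(x))=-\nabla\phi(x)$.

We first estimate the map $T$ applied to $\mu$. The argument uses the following elementary inequality.

\begin{lemma}\label{lem:samelaw}
If $V,V'\in L^q(\mathbb P)$ have the same law, then $\E(V-V')_+^q\lesssim\|V\|_q^{q-1}\|(V-V')_-\|_q$.
\end{lemma}

\begin{proof}
Let $\Phi(t)=t|t|^{q-1}$. The variable $\Phi(V)-\Phi(V')$ is centered, so its positive and negative parts have the same mean. The positive part is at least $2^{1-q}(V-V')_+^q$. The negative part is at most $q(|V|^{q-1}+|V'|^{q-1})(V-V')_-$. Apply H\"older's inequality.
\end{proof}

\begin{lemma}\label{lem:semidiscrete}
We have $\|\nabla\phi\|_p\lesssim W_p(T_\#\mu,\mu)$.
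\end{lemma}

\begin{proof}
Let $Z\sim\mu$ and $Y=T(Z)$. Choose $Z'\sim\mu$ so that $(Y,Z')$ is an optimal coupling for $W_p$. Put $A=\ds(Z,Y)=|\nabla\phi(Z)|$ and $A'=\ds(Z',Y)$. We must show that $\|A\|_p\lesssim\|A'\|_p$. Since $\phi(Z)+\psi(Y)=A^2/2$ and $\phi(Z')+\psi(Y)\le A'^2/2$,
\begin{equation}\label{eq:gap}
\phi(Z)-\phi(Z')\ge\tfrac12A^2-\tfrac12A'^2.
\end{equation}

\emph{Step 1: linearization.} Set $F=v(Z,Z')-v(Z,Y)$ if $A+A'\le\delta_0$, and $F=0$ otherwise. Then $|F|\lesssim A'$. For $\zeta\in C^2(M)$,
\[
\bigl|\zeta(Z')-\zeta(Z)-\nabla\zeta(Z)\cdot(F-\nabla\phi(Z))\bigr|\lesssim(A+A')^2\bigl(\cM D_2\zeta(Z)+\cM D_2\zeta(Z')\bigr).
\]
This is \eqref{eq:taylor} when $A+A'\le\delta_0$, and it is trivial otherwise. Take expectations, using $\E\zeta(Z')=\E\zeta(Z)$, H\"older's inequality and the maximal theorem. With $\bar F(z)=\E[F\mid Z=z]$, we get
\begin{equation}\label{eq:weakeq}
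\Bigl|\int\nabla\zeta\cdot(\nabla\phi-\bar F)\dd\mu\Bigr|\lesssim\|A+A'\|_p^2\,\|\zeta\|_{W^{2,q'}(M)}.
\end{equation}
By density this holds for all $\zeta\in H^2(M)$.

Let $\nabla h$ be the $L^2(\mu)$ projection of $\bar F$ onto gradients. By Lemma~\ref{lem:elliptic}, $\|h\|_{W^{1,p}(\Omega)}\lesssim\|A'\|_p$. Put $\chi=\phi-h-\int(\phi-h)\dd\mu$. For $f\in L^2_0$, take $\zeta=\Ext\cL^{-1}f$ in \eqref{eq:weakeq}. The left side becomes $|\langle f,\chi\rangle|$, and $\|\zeta\|_{W^{2,q'}}\lesssim\|f\|_{q'}$ by Lemma~\ref{lem:elliptic}. By duality,
\begin{equation}\label{eq:chi}
\|\chi\|_q\lesssim\|A+A'\|_p^2 .
\end{equation}

\emph{Step 2: using that $Z$ and $Z'$ have the same law.} Let $H=\cM|\nabla\Ext h|$. By \eqref{eq:lusin}, almost surely $|h(Z)-h(Z')|\lesssim(A+A')(H(Z)+H(Z'))$. With \eqref{eq:gap} and Young's inequality, this gives
\[
\chi(Z)-\chi(Z')\ge\tfrac14A^2-Q,\qquad Q:=C\bigl(A'^2+H(Z)^2+H(Z')^2\bigr),
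\]
and $\|Q\|_q\lesssim\|A'\|_p^2$. Apply Lemma~\ref{lem:samelaw} to $V=\chi(Z)$ and $V'=\chi(Z')$. We have $(V-V')_-\le Q$ and $A^2\le4(V-V')_++4Q$. Using \eqref{eq:chi},
\[
\|A\|_p^p\lesssim\|\chi\|_q^{q-1}\|Q\|_q+\|Q\|_q^q\lesssim\|A+A'\|_p^{p-2}\|A'\|_p^2 .
\]
All these norms are finite, so $\|A\|_p\lesssim\|A'\|_p$.
\end{proof}

The first marginal $\alpha$ may be singular. The next two lemmas allow us to replace it by $\mu$.

\begin{lemma}\label{lem:majorant}
There is a $4$-Lipschitz function $\Theta:M\to[0,\diam M]$ such that $\ds(x,y)\le\Theta(x)$ on $\Gamma$ and $\|\Theta\|_p\lesssim\|\nabla\phi\|_p$.
\end{lemma}

\begin{proof}
Set $\Theta(z)=\max_{(x,y)\in\Gamma}(\ds(x,y)-4\ds(x,z))$. Only the norm bound needs proof. Let $H=\cM|\nabla\Ext(\phi-\int\phi\dd\mu)|$, where $\phi$ is restricted to $\Omega$ before being extended. By Poincar\'e's inequality and the maximal theorem, $\|\cM H\|_p\lesssim\|\nabla\phi\|_p$. So it suffices to show that $\Theta\lesssim\cM H$ almost everywhere in $\Omega$.

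Fix a point $z\in\Omega$ at which $\phi$ is differentiable, $|\nabla\phi(z)|\le H(z)\le\cM H(z)$, and \eqref{eq:lusin} applies. Let $(x,y)\in\Gamma$ and $t=\ds(x,y)$. We may assume that $\ds(x,z)<t/4$. Using $T(z)$ as a competitor in the definition of $\phi(x)$ gives
\[
\phi(x)\le\phi(z)+c(x,T(z))-c(z,T(z))\le\phi(z)+tH(z)+t^2/32 .
\]
For $z'\in\Omega\cap B(y,t/4)$, we have $\phi(z')\le c(z',y)-\psi(y)\le\phi(x)-15t^2/32$. Hence, for almost every such $z'$,
\[
\tfrac7{16}t^2\le\phi(z)-\phi(z')+tH(z)\lesssim t\bigl(H(z)+H(z')\bigr).
\]
The set $\Omega\cap B(y,t/4)$ has volume $\gtrsim t^d$ and lies in $B(z,2t)$. Averaging over $z'$ gives $t\lesssim\cM H(z)$.
\end{proof}

For $\delta>0$, let $\osc_\delta(z)$ be the diameter of the set of points $y$ such that $(x,y)\in\Gamma$ for some $x$ with $\ds(x,z)\le\delta\Theta(z)$.

\begin{lemma}\label{lem:osc}
For all sufficiently small $\delta$, we have $\|\osc_\delta\|_p^p\lesssim\delta\|\Theta\|_p^p$.
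\end{lemma}

\begin{proof}
For $\delta\le1$, Lemma~\ref{lem:majorant} gives $\osc_\delta\le12\Theta$. Fix $c_0\le1/24$ with $3c_0\diam M\le\delta_0$. Let $z_0\in\Omega$ satisfy $\Theta(z_0)>0$, and put $t=c_0\Theta(z_0)$. Then $\Theta\asymp t$ on $B(z_0,3t)$.

Work in normal coordinates at $z_0$, and write $B_s(z)$ for Euclidean balls. For a fixed large $K$, the function $\Psi=K|x|^2-\phi$ is convex on $B_{3t}(0)$. It is $Ct$-Lipschitz there, because $|\nabla\phi|\le\Theta$ almost everywhere. If $(x,y)\in\Gamma$, then $2Kx+v(x,y)^\flat\in\partial\Psi(x)$. The point $y=\exp_xv(x,y)$ is a Lipschitz function of $x$ and of this subgradient. So, with $s=C\delta t$ and $\delta$ small enough that $4s\le t$,
\[
\osc_\delta(z)\lesssim s+\diam\partial\Psi(B_s(z)),\qquad z\in B_t(0).
\]

Let $P$ be the mean of $\nabla\Psi$ on $B_{4s}(z)$. Let $P'\in\partial\Psi(x)$ with $x\in B_s(z)$ and $P'\ne P$, and let $e$ be the unit vector in the direction of $P'-P$. For almost every $x'\in B_s(x+2se)$, monotonicity gives
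\[
(\nabla\Psi(x')-P)\cdot(x'-x)\ge(P'-P)\cdot(x'-x)\ge s|P'-P| .
\]
Thus $|\nabla\Psi(x')-P|\ge|P'-P|/3$ on that ball. Poincar\'e's inequality in $BV$ and the bound $|D^2\Psi|\le\Delta\Psi$ between measures now give
\[
\diam\partial\Psi(B_s(z))\lesssim s^{-d}\int_{B_{4s}(z)}|\nabla\Psi-P|\lesssim s^{1-d}\Delta\Psi(B_{4s}(z)).
\]
Integration by parts against a cutoff shows that $\Delta\Psi(B_{2t}(0))\lesssim t^d$. Integrating in $z$, we get $\int_{B(z_0,t)}\osc_\delta\lesssim st^d$. Since $\osc_\delta\lesssim t$ on this ball,
\[
\int_{B(z_0,t)}\osc_\delta^p\dd\mu\lesssim\delta t^{d+p}\lesssim\delta\int_{B(z_0,t/5)}\Theta^p\dd\mu .
\]
By Vitali's lemma, countably many balls $B(z_0,t)$ cover $\Omega\cap\{\Theta>0\}$ while the balls $B(z_0,t/5)$ are disjoint. Summing over them proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:CZ}]
Let $(X,Y)\sim\pi$. Choose $Z\sim\mu$ so that $A:=\ds(X,Z)$ satisfies $\|A\|_p=W_p(\alpha,\mu)$. If $A\le\delta\Theta(Z)$, then $\ds(T(Z),Y)\le\osc_\delta(Z)$. Otherwise,
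\[
\ds(T(Z),Y)\le\Theta(Z)+A+\Theta(X)\le2\Theta(Z)+5A\le7A/\delta .
\]
The three preceding lemmas give
\[
\|\Theta\|_p\lesssim W_p(T_\#\mu,\mu)\le\|\ds(T(Z),Y)\|_p+W_p(\beta,\mu)\lesssim\delta^{1/p}\|\Theta\|_p+\delta^{-1}W_p(\alpha,\mu)+W_p(\beta,\mu).
\]
Fix $\delta$ small enough to absorb the first term on the right. The theorem follows from $\ds(X,Y)\le\Theta(X)\le\Theta(Z)+4A$.
\end{proof}

\subsection{The error in the linear response}

\begin{lemma}\label{lem:remainder}
Let $\alpha,\beta,\pi$ be as in Theorem~\ref{thm:CZ}, and put $w=W_{p}(\alpha,\mu)+W_{p}(\beta,\mu)$ with $p=2d+4$. For $\zeta\in H^2(M)$ and $0<s\le1$,
\[
\Bigl|\int S_s\zeta\dd(\beta-\alpha)-\int\nabla S_s\zeta(x)\cdot v(x,y)\dd\pi\Bigr|\lesssim w^2(1+w/s)^d\|\zeta\|_{H^2(M)}.
\]
\end{lemma}

\begin{proof}
Take $X,Y,Z$ as in the last proof, and put $A=\ds(X,Y)+\ds(X,Z)$. By Theorem~\ref{thm:CZ}, $\|A\|_p\lesssim w$. For every point $x$ of the geodesic from $X$ to $Y$, the ball $B(x,s)$ lies in $B(Z,s+A)$. Hence \eqref{eq:smooth2} gives $|\nabla^2S_s\zeta(x)|\lesssim(1+A/s)^d\cM D_2\zeta(Z)$. By Taylor's formula along the geodesic, the quantity to be estimated is at most
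\[
C\,\E\bigl[A^2(1+A/s)^d\cM D_2\zeta(Z)\bigr]\lesssim\|A\|_p^2\,\|1+A/s\|_p^d\,\|\zeta\|_{H^2(M)} .
\]
Here we used H\"older's inequality with $(2+d)/p=1/2$, and the maximal theorem.
\end{proof}

\subsection{Comparing the increments}

The sampling error in Lemma~\ref{lem:exchange} grows as fewer points remain. We compensate by choosing a smoothing scale that depends on the increment.

\begin{proposition}\label{prop:increment}
Let $i\in I$ and $s_i=\max(r,n_i^{-1/d})$. Then
\[
\E\|g_i-u_i\|_2^2\lesssim\ell_nr^2s_i^2/|I|^2 .
\]
\end{proposition}

\begin{proof}
For the moment let $s\in[r,1]$ be arbitrary. For $f\in L_0^2$, put $\zeta_f=S_s\Ext\cL^{-1}f$ and $\bar\zeta_f=\zeta_f-\int\zeta_f\dd\mu$. By Lemma~\ref{lem:elliptic}, \eqref{eq:smooth1} and \eqref{eq:smooth3},
\begin{equation}\label{eq:zeta}
\|\bar\zeta_f-\cL^{-1}f\|_2+s\|\nabla(\zeta_f-\cL^{-1}f)\|_2\lesssim s^2\|f\|_2,\qquad
\sup_M|\nabla\zeta_f|^2\lesssim\ell_ns^{2-d}\|f\|_2^2 .
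\end{equation}

\emph{Step 1: the linear response.} Let $\mathcal S$ be the functional of Lemma~\ref{lem:exchange} for $F_f=\nabla\zeta_f$, and set
\[
\mathcal R(f):=\frac1{|I|}\sum_{j\in I}\nabla_jW\cdot\nabla\zeta_f(\xi_j)-2a_i\int\zeta_f\dd(\mu_n-\nu_m).
\]
Since $\E_i\int\zeta_f\dd(\mu_n-\nu_m)=\sum_{j<i}a_j\bar\zeta_f(\xi_j)$, identity \eqref{eq:subsample} reads
\begin{equation}\label{eq:response}
\int\nabla g_i\cdot\nabla\zeta_f\dd\mu=\E_i[\mathcal S(f)+\mathcal R(f)]+2a_i\sum_{j<i}a_j\bar\zeta_f(\xi_j).
\end{equation}
By \eqref{eq:gradient}, $\mathcal R(f)$ is $2/|I|$ times the difference estimated in Lemma~\ref{lem:remainder}, with $\zeta=\Ext\cL^{-1}f$, with $\alpha$ the empirical measure of $I$ and with $\beta$ the other measure. Lemmas~\ref{lem:exchange}, \ref{lem:remainder} and \ref{lem:moments} therefore give
\begin{equation}\label{eq:SR}
\E\|\mathcal S\|^2\lesssim\frac{\ell_ns^{2-d}r^2}{n_i|I|^2},\qquad\E\|\mathcal R\|^2\lesssim\frac{r^4}{|I|^2}.
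\end{equation}
Now take $s=s_i$. Since $s^{-d}\le n_i$ and $r\le s$, both bounds are $\lesssim\ell_nr^2s^2/|I|^2$.

\emph{Step 2: low frequencies.} Let $\Pi$ be the projection onto the span of the $e_k$ with $\lambda_k\le s^{-2}$. If $f=\Pi f$, then
\[
\langle g_i,f\rangle=\int\nabla g_i\cdot\nabla\cL^{-1}f\dd\mu,\qquad
\langle u_i,f\rangle=2a_i\sum_{j<i}a_j\cL^{-1}f(\xi_j).
\]
By \eqref{eq:zeta} and \eqref{eq:response},
\[
\|\Pi(g_i-u_i)\|_2\lesssim s\|\nabla g_i\|_2+\E_i\bigl[\|\mathcal S\|+\|\mathcal R\|\bigr]+\frac1{|I|}\Bigl(\sum_{\lambda_k\le s^{-2}}\Bigl|\sum_{j<i}a_j(\bar\zeta_{e_k}-\cL^{-1}e_k)(\xi_j)\Bigr|^2\Bigr)^{1/2}.
\]
The first two terms have the required second moments, by Lemma~\ref{lem:exchange} and Step~1. In the last term, the summands indexed by $j$ are independent and centered. There are $O(s^{-d})$ values of $k$, by \eqref{eq:weyl}. The second moment of this term is thus at most
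\[
C|I|^{-2}\tau s^{4-d}\lesssim|I|^{-2}s^2\,n^{-1}r^{2-d}\le|I|^{-2}s^2r^2 .
\]

\emph{Step 3: high frequencies.} We have $\|g_i-\Pi g_i\|_2\le s\|\nabla g_i\|_2$, which Lemma~\ref{lem:exchange} controls. Finally, by \eqref{eq:weyl},
\[
\E\|u_i-\Pi u_i\|_2^2\le\frac{4\tau}{|I|^2}\sum_{s^{-2}<\lambda_k\le r^{-2}}\lambda_k^{-2}
\lesssim\frac{s^2}{n|I|^2}\sum_{\lambda_k\le r^{-2}}\lambda_k^{-1}\lesssim\frac{\ell_nr^2s^2}{|I|^2}.\qedhere
\]
\end{proof}

\section{Central limit theorems}\label{sec:clt}

Since $\max_ia_i^2\le\tau/n$, we have $\sum_ia_i^4\le\tau^2/n$. Distinct unordered pairs contribute orthogonal terms to $U$, so
\begin{equation}\label{eq:varU}
\Var U=2\tau^2\bigl(1+O(n^{-1})\bigr)\sum_{\lambda_k\le r^{-2}}\lambda_k^{-2}.
\end{equation}

\subsection{A square-integrable Green kernel ($d=2,3$)}

\begin{proposition}\label{prop:low}
For $d\in\{2,3\}$, we have $U/\tau\weak\sum_k\lambda_k^{-1}(\gamma_k^2-1)$ and $\tau^{-2}\Var U\to2\sum_k\lambda_k^{-2}$.
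\end{proposition}

\begin{proof}
By \eqref{eq:weyl}, $\sum_k\lambda_k^{-2}<\infty$. So the limiting series converges in $L^2$, and the variance statement follows from \eqref{eq:varU}. For fixed $K$ and large $n$, the first $K$ modes contribute to $U/\tau$ the quantity
\[
\sum_{k\le K}\lambda_k^{-1}\Bigl[\Bigl(\tau^{-1/2}\sum_ia_ie_k(\xi_i)\Bigr)^2-\tau^{-1}\sum_ia_i^2e_k(\xi_i)^2\Bigr].
\]
The eigenfunctions are bounded and orthonormal, and $\max_ia_i^2/\tau\to0$. By the Lindeberg theorem and the law of large numbers, this converges in law to $\sum_{k\le K}\lambda_k^{-1}(\gamma_k^2-1)$. The other modes contribute a centered variable of variance at most $2\sum_{k>K}\lambda_k^{-2}$. Let $K\to\infty$.
\end{proof}

\subsection{The critical kernel ($d=4$)}

\begin{proposition}\label{prop:critical}
For $d=4$, we have $\Var U\sim\tau^2|\Omega|\log n/(16\pi^2)$ and $U/\sqrt{\Var U}\weak\mathcal N(0,1)$.
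\end{proposition}

\begin{proof}
By \eqref{eq:weyl}, $\#\{k:\lambda_k\le\Lambda\}\sim|\Omega|\Lambda^2/(32\pi^2)$. Summation by parts gives $\sum_{\lambda_k\le\Lambda}\lambda_k^{-2}\sim|\Omega|\log\Lambda/(16\pi^2)$. Taking $\Lambda=r^{-2}=\sqrt n$ in \eqref{eq:varU} gives the variance.

Let $G_2(x,y)=\sum_{\lambda_k\le r^{-2}}\lambda_k^{-2}e_k(x)e_k(y)$. Summing \eqref{eq:spectral} over dyadic bands gives $|G|\lesssim\sqrt n$ and $\int G(x,y)^2\dd\mu(y)=G_2(x,x)\lesssim\log n$. Conditioning on $\xi_i$ and expanding the fourth power, we get
\[
\E u_i(\xi_i)^4\lesssim a_i^4\Bigl(\tau^2\log^2n+n\log n\sum_ja_j^4\Bigr)\lesssim a_i^4\tau^2\log^2n .
\]
Hence $\sum_i\E u_i(\xi_i)^4\lesssim n^{-1}(\Var U)^2$, which is Lyapunov's condition.

The conditional variance of the $i$th increment is $\|u_i\|_2^2=4a_i^2\sum_{j,l<i}a_ja_lG_2(\xi_j,\xi_l)$. Separating the diagonal terms gives
\[
\Var\|u_i\|_2^2\lesssim a_i^4\Bigl(\log^2n\sum_ja_j^4+\tau^2\sum_k\lambda_k^{-4}\Bigr)\lesssim a_i^4\tau^2 .
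\]
So $\sum_i\|u_i\|_2^2$ has mean $\Var U$ and standard deviation $O(\tau^2)=o(\Var U)$. The martingale central limit theorem \cite[Corollary~3.1]{HH80} applies.
\end{proof}

\subsection{The variance constant on the torus ($d\ge5$)}

In this subsection we work in the setting of Theorem~\ref{thm:high}. We take $S_s$ to be convolution with $\eta_s=s^{-d}\eta(\cdot/s)$, periodized when it acts on the torus. Since $d\ge5$, Parseval's identity gives, for $l\le n$ and $s\le1$,
\begin{equation}\label{eq:green}
\E\Bigl\|\eta_s*\cL^{-1}\sum_{j\le l}(\delta_{X_j}-\mu)\Bigr\|_2^2\lesssim ns^{4-d}.
\end{equation}

Let $\phi_n$ be the centered Kantorovich potential such that $\mathrm{id}-\nabla\phi_n$ is the optimal map from $\mu$ to $\mu_n$. It is unique by \cite{McC01}. On $\R^d$, define
\[
\varphi_n(x)=r^{-2}\phi_n(rx),\qquad\sT_n=\mathrm{id}-\nabla\varphi_n,\qquad\omega_n=\sum_{j\le n}\sum_{z\in\mathbb Z^d}\delta_{(X_j+z)/r}.
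\]
The pair $(\omega_n,\varphi_n)$ is stationary, the function $|x|^2/2-\varphi_n$ is convex, and $\sT_n$ pushes Lebesgue measure to $\omega_n$. Moreover,
\begin{equation}\label{eq:micro}
\sup_n\E|\nabla\varphi_n(0)|^p<\infty\quad\text{for all }p<\infty,\qquad\sup_n\E\varphi_n(0)^2<\infty .
\end{equation}
The first bound follows from Theorem~\ref{thm:CZ} and Lemma~\ref{lem:moments}. For the second, apply Lemma~\ref{lem:remainder} with $\alpha=\mu$, $\beta=\mu_n$, $s=r$ and $\zeta=\cL^{-1}f$. Taking the supremum over unit vectors $f\in L_0^2$ gives
\[
\|\eta_r*\phi_n+\eta_r*\cL^{-1}(\mu_n-\mu)\|_2\lesssim w^2(1+w/r)^d .
\]
With \eqref{eq:green} and $\|\phi_n-\eta_r*\phi_n\|_2\lesssim r\|\nabla\phi_n\|_2$, this yields $\E\|\phi_n\|_2^2\lesssim r^4$, as required.

\begin{lemma}\label{lem:local}
Let $\omega$ be a Poisson process of unit intensity. There is a measurable map $\omega\mapsto\sT_\omega$ such that $(\omega_n,\sT_n)\weak(\omega,\sT_\omega)$ for the product of the vague and $L^2_{\rm loc}$ topologies. The limit is stationary and ergodic.
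\end{lemma}

\begin{proof}
By convexity and \eqref{eq:micro}, the functions $\varphi_n$ are tight for locally uniform convergence. By convexity again, this mode of convergence implies convergence of the gradients in $L^2_{\rm loc}$. Any subsequential limit $(\omega,\varphi)$ is stationary, has $\omega$ Poisson, and satisfies the bounds in \eqref{eq:micro}. The map $\sT=\mathrm{id}-\nabla\varphi$ pushes Lebesgue measure to $\omega$. Indeed, by \eqref{eq:micro}, for fixed $R$ the expected volume of $\{x:|x|>R',\ |\sT_nx|\le R\}$ tends to zero as $R'\to\infty$, uniformly in $n$.

Take two limits $(\omega,\varphi)$ and $(\omega,\varphi')$, coupled to be conditionally independent given $\omega$. The triple is stationary. For an atom $y$ of $\omega$, put $\psi(y)=\inf_x(|x-y|^2/2-\varphi(x))$. Then
\[
\varphi(0)+\psi(\sT0)=\tfrac12|\sT0|^2,\qquad\varphi(0)+\psi(\sT'0)\le\tfrac12|\sT'0|^2 .
\]
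Almost surely $\varphi$ is differentiable at $0$, and then equality in the second relation forces $\sT'0=\sT0$. By the mass transport principle, $\psi(\sT0)$ and $\psi(\sT'0)$ have the same law, namely the Palm law of the mark $\psi$. This law is integrable by the first relation. Hence $\E|\sT0|^2\le\E|\sT'0|^2$. By symmetry equality holds, so $\sT0=\sT'0$ almost surely. By stationarity, $\sT=\sT'$ almost everywhere.

Using the same limit twice shows that $\sT$ is a function of $\omega$. Using two different limits shows that this function does not depend on the subsequence. An equivariant function of a Poisson process is ergodic.
\end{proof}

\begin{proposition}\label{prop:high}
Fix $\theta\in(0,1)$, and let $i=\lceil\theta n\rceil$ and $\hat g_n=nr^{-2}g_i$. Then $\E\|\hat g_n\|_2^2$ converges.
\end{proposition}

\begin{proof}
For $0<\delta<1<R$, write
\[
\hat g_n=(\hat g_n-\eta_{\delta r}*\hat g_n)+(\eta_{\delta r}-\eta_{Rr})*\hat g_n+\eta_{Rr}*\hat g_n .
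\]
By Lemma~\ref{lem:exchange}, the first term has mean square norm $O(\delta^2)$. It therefore suffices to show that the mean square norm of the second term converges, and that
\begin{equation}\label{eq:lowfreq}
\lim_{R\to\infty}\limsup_{n\to\infty}\E\|\eta_{Rr}*\hat g_n\|_2^2=0 .
\end{equation}

\emph{Step 1: the middle scales.} By stationarity it is enough to consider the value at $0$. The function $\eta_\delta-\eta_R$ is radial with integral zero, so it equals $\operatorname{div}\Xi$ for a smooth field $\Xi$ supported in $B_R(0)$. Split $\omega_n=\omega_n^-+\omega_n^+$ according to whether the label $j$ satisfies $j<i$ or $j\ge i$. Integration by parts, \eqref{eq:subsample} and \eqref{eq:gradient} give
\[
\bigl((\eta_{\delta r}-\eta_{Rr})*\hat g_n\bigr)(0)=\frac{2n}{n_i}\E_iQ_n,\qquad
Q_n:=\int_{\R^d}\1_{\{\sT_nx\in\omega_n^+\}}\,\Xi(\sT_nx)\cdot(x-\sT_nx)\dd x .
\]
The integrand vanishes unless $|\nabla\varphi_n(x)|\ge|x|-R$. By \eqref{eq:micro} and Minkowski's inequality, $Q_n$ is bounded in $L^4(\mathbb P)$. For the same reason, the contribution of $\{|x|>R'\}$ tends to zero in $L^4(\mathbb P)$ as $R'\to\infty$, uniformly in $n$.

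Resample $X_i,\dots,X_n$ and mark the resulting objects with a prime. Then $\E(\E_iQ_n)^2=\E[Q_nQ_n']$. The triple $(\omega_n^-,\omega_n^+,\omega_n'^+)$ converges in law to independent Poisson processes $(\omega^-,\omega^+,\omega'^+)$. By Lemma~\ref{lem:local}, in any joint limit the two maps are $\sT_{\omega^-+\omega^+}$ and $\sT_{\omega^-+\omega'^+}$. So all five objects converge jointly. The limiting processes have no common atoms, so in a Skorokhod representation the integrands converge locally in measure. They are also locally bounded. Thus $(Q_n,Q_n')$ converges in law, and $\E[Q_nQ_n']$ converges by uniform integrability. Finally, $n/n_i\to1/(1-\theta)$.

\emph{Step 2: the large scales.} Use \eqref{eq:response} with $s=Rr$. Its left side equals $\langle\eta_s*g_i,f\rangle$. By \eqref{eq:SR} and \eqref{eq:green},
\[
\E\|\eta_{Rr}*\hat g_n\|_2^2\lesssim\frac{R^{2-d}}{1-\theta}+R^{4-d}+n^2r^{-4}\,\E\|\mathcal R\|^2 .
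\]
Taylor's formula with integral remainder gives $\mathcal R(f)=2n^{-1}r^2\int\nabla^2\cL^{-1}f:\Sigma_n\dd\mu$. Here $\Sigma_n$ is the stationary matrix field whose value at the origin is
\[
\Sigma_n(0)=\int_{\R^d}\int_0^1t\,\eta_R\bigl(x-t\nabla\varphi_n(x)\bigr)\nabla\varphi_n(x)^{\otimes2}\dd t\dd x .
\]
A Hessian on the torus has integral zero. Hence $n^2r^{-4}\E\|\mathcal R\|^2\le4\,\E|\Sigma_n(0)-\bar\Sigma|^2$ for any constant matrix $\bar\Sigma$. We have
\[
|\eta_R(x-t\nabla\varphi_n)-\eta_R(x)|\lesssim R^{-d-1}|\nabla\varphi_n|\,\1_{\{|x|\le R+|\nabla\varphi_n|\}} .
\]
By \eqref{eq:micro} and Minkowski's inequality, $\Sigma_n(0)$ therefore differs from $\frac12\int\eta_R\nabla\varphi_n^{\otimes2}$ by $O(1/R)$ in $L^2(\mathbb P)$. By Lemma~\ref{lem:local} and \eqref{eq:micro}, this last integral converges, in law and with all moments, to $\frac12\int\eta_R(x)(x-\sT_\omega x)^{\otimes2}\dd x$. As $R\to\infty$, the mean ergodic theorem shows that this converges in $L^2(\mathbb P)$ to $\bar\Sigma:=\frac12\E(\sT_\omega0)^{\otimes2}$. This proves \eqref{eq:lowfreq}.
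\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
As $i$ runs through $I$, the number $n_i$ runs through $1,\dots,|I|$. Since $r_{|I|}\le r$,
\[
\sum_{i\in I}s_i^2\le|I|r^2+\sum_{l\le|I|}l^{-2/d}\lesssim|I|r^2 .
\]
Proposition~\ref{prop:increment} and \eqref{eq:mart} now give $\E|W-\E W-U|^2\lesssim\ell_nr^4/n$, which is the stated bound. For $d\ge5$, \eqref{eq:varU} and \eqref{eq:weyl} give $\Var U\lesssim n^{-2}r^{4-d}=n^{-1-4/d}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\tau\ge1/n$, Theorem~\ref{thm:approx} shows that $\tau^{-2}\E|W-\E W-U|^2$ tends to zero for $d\le3$ and stays bounded for $d=4$. The limit laws follow from Propositions~\ref{prop:low} and~\ref{prop:critical} and Slutsky's theorem. The variance asymptotics follow from the triangle inequality in $L^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:high}]
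By \eqref{eq:mart},
\[
n^{1+4/d}\Var W=\int_0^1\E\|nr^{-2}g_{\lceil\theta n\rceil}\|_2^2\dd\theta .
\]
The integrand converges pointwise by Proposition~\ref{prop:high}. We have $\E\|u_i\|_2^2\lesssim n^{-3}r^{4-d}=n^{-2}r^4$. With Proposition~\ref{prop:increment}, this bounds the integrand by $C(1-\theta)^{-2/d}$. Dominated convergence gives the limit $\kappa_d$. Its positivity and the Gaussian limit follow from the theorem of Feng quoted before the statement.
\end{proof}

\appendix

\section{Sobolev and spectral estimates}\label{app:analysis}

In each of the cases (a)--(c), $\Omega$ is a connected Lipschitz domain. Hence $\mu(B(x,t))\asymp t^d$ for $x\in\overline\Omega$ and $t\le\diam M$, and the Poincar\'e and Sobolev inequalities hold. Stein's construction gives one extension operator $\Ext$, bounded from $W^{j,t}(\Omega)$ to $W^{j,t}(M)$ for all $j$ and $t$.

\paragraph{Pointwise inequalities.}
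Let $h\in W^{1,p}(M)$ and $\zeta\in C^2(M)$. Then
\begin{align}
|h(x)-h(y)|&\lesssim\ds(x,y)\bigl(\cM|\nabla h|(x)+\cM|\nabla h|(y)\bigr),\label{eq:lusin}\\
|\zeta(y)-\zeta(x)-\nabla\zeta(x)\cdot v(x,y)|&\lesssim\ds(x,y)^2\bigl(\cM D_2\zeta(x)+\cM D_2\zeta(y)\bigr).\label{eq:taylor}
\end{align}
The first holds for $x,y$ outside a null set, and the second for all $x,y$. The Euclidean versions are in \cite{BH93}. They transfer to nearby points of $M$ through charts, in which $v(x,y)=y-x+O(|y-x|^2)$. For distant points, \eqref{eq:lusin} follows from Poincar\'e's inequality and \eqref{eq:taylor} is trivial.

\paragraph{Mollifiers.}
Fix a smooth radial probability density $\eta$ supported in the unit ball, and a finite smooth partition of unity $(\chi_l)$ subordinate to charts. For $0<s\le1$, set $S_s\zeta=\sum_l(\chi_l\zeta)*\eta_{c_1s}$. Each convolution is computed in its chart, and $c_1>0$ is a small constant. The usual estimates for an even mollifier give
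\begin{gather}
\|\zeta-S_s\zeta\|_{L^2(M)}+s\|\nabla(\zeta-S_s\zeta)\|_{L^2(M)}\lesssim s^2\|\zeta\|_{H^2(M)},\label{eq:smooth1}\\
|\nabla^jS_s\zeta(x)|\lesssim s^{-d}\int_{B(x,s)}D_j\zeta,\qquad j=1,2.\label{eq:smooth2}
\end{gather}
In particular, $|\nabla S_s\zeta|\lesssim s^{-d/t}\|\zeta\|_{W^{1,t}}$. For $d\ge3$, use the Sobolev inequality with $t=2d/(d-2)$. For $d=2$, use $\|\cdot\|_{L^t}\lesssim\sqrt t\,\|\cdot\|_{H^1}$ with $t=2\log(e/s)$. This gives
\begin{equation}\label{eq:smooth3}
\sup_M|\nabla S_s\zeta|^2\lesssim\ell_ns^{2-d}\|\zeta\|_{H^2(M)}^2,\qquad r_n\le s\le1 .
\end{equation}

\begin{lemma}\label{lem:elliptic}
Let $2\le p<\infty$ and $1<t\le2$.
\begin{enumerate}
\item[(i)] If $F\in L^p(\mu)$ is a vector field, and $h\in H^1(\Omega)\cap L_0^2$ satisfies $\int(\nabla h-F)\cdot\nabla\zeta\dd\mu=0$ for all $\zeta\in H^1(\Omega)$, then $\|h\|_{W^{1,p}(\Omega)}\lesssim\|F\|_p$.
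\item[(ii)] If $f\in L_0^2$, then $\|\cL^{-1}f\|_{W^{2,t}(\Omega)}\lesssim\|f\|_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $\rho$ is constant. In cases (a) and (b), both statements are classical Calder\'on--Zygmund estimates. In case (c), statement (i) is the $L^p$ boundedness of the Helmholtz projection, due to Geng and Shen \cite{GS10}, and (ii) is the theorem of Adolfsson and Jerison \cite{AJ94}. (The planar case of (ii) also follows from the case $d=3$, applied to $\Omega\times(0,1)$.)

For general $\rho$, the field $\nabla(\rho h)$ is the unweighted projection of $\rho F+h\nabla\rho$ onto gradients. So $\|h\|_{W^{1,l}}\lesssim\|F\|_l+\|h\|_l$ for every $l\in[2,p]$ such that $h\in L^l$. Starting from $\|h\|_{H^1}\lesssim\|F\|_2$, finitely many applications of the Sobolev inequality give (i).

For (ii), let $u=\cL^{-1}f$. With $F$ and $h$ as in (i), we have $\int\nabla u\cdot F\dd\mu=\langle f,h\rangle$. Taking $p=t/(t-1)$ gives $\|\nabla u\|_t\lesssim\|f\|_t$. Since $u$ solves the unweighted Neumann problem $-\Delta u=f+\nabla\log\rho\cdot\nabla u$, statement (ii) follows.
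\end{proof}

\paragraph{The spectrum.}
Let $|B_1^d|$ be the volume of the Euclidean unit ball. Weyl's law states that
\begin{equation}\label{eq:weyl}
\#\{k:\lambda_k\le\Lambda\}\sim(2\pi)^{-d}|B_1^d|\,|\Omega|\,\Lambda^{d/2}.
\end{equation}
For constant $\rho$ this is classical; see \cite{NS05} for Lipschitz boundaries. In general, the substitution $\tilde u=\sqrt\rho\,u$ places $\int|\nabla u|^2\dd\mu$ between the two forms $(1\pm\varepsilon)\int_\Omega|\nabla\tilde u|^2\pm C_\varepsilon\int_\Omega\tilde u^2$. The min--max principle then gives \eqref{eq:weyl}.

For $d\ge2$, the Sobolev or Nash inequality bounds the kernel of $e^{-t\cL}$ by $Ct^{-d/2}$ for $t\le1$ \cite[Section~2.4]{Dav89}. Taking $t=1/\Lambda$ gives
\begin{equation}\label{eq:spectral}
\sum_{\lambda_k\le\Lambda}e_k(x)^2\lesssim\Lambda^{d/2},\qquad\Lambda\ge1 .
\end{equation}

\section{Moments of the matching distance}

The following bound is well known on cubes and closed manifolds. We adapt the argument of Ledoux \cite{Led17} to cover our setting.

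\begin{lemma}\label{lem:moments}
For every $2\le p<\infty$, we have $\E W_p(\mu_n,\mu)^p\lesssim r_n^p$.
\end{lemma}

\begin{proof}
Let $s=n^{-1/d}$. The Voronoi cells $Q_j$ of a maximal $s$-separated set $\{z_j\}\subset\Omega$ have diameter at most $2s$ and measure $\asymp s^d$. Let $j(x)$ be the index of the cell containing $x$, and put $\tilde\mu=n^{-1}\sum_i\mu(\,\cdot\mid Q_{j(X_i)})$. Then $W_p(\mu_n,\tilde\mu)\le2s$.

On a connected Lipschitz domain, every Lipschitz function $\zeta$ satisfies
\[
\Bigl|\zeta(y)-\int\zeta\dd\mu\Bigr|\lesssim\int\ds(x,y)^{1-d}|\nabla\zeta(x)|\dd\mu(x).
\]
Average this over $y\in Q_j$ and apply the Hahn--Banach theorem. We obtain vector fields $K_j$ with $|K_j(x)|\lesssim(s+\ds(x,z_j))^{1-d}$ and
\[
\int\zeta\dd\mu(\,\cdot\mid Q_j)-\int\zeta\dd\mu=\int K_j\cdot\nabla\zeta\dd\mu .
\]
Hence $F=n^{-1}\sum_i(K_{j(X_i)}-\E K_{j(X_i)})$ satisfies $\int\zeta\dd(\tilde\mu-\mu)=\int F\cdot\nabla\zeta\dd\mu$. The curve $(1-t)\mu+t\tilde\mu$ thus solves the continuity equation with flux $F\mu$, and it dominates $(1-t)\mu$. The Benamou--Brenier bound gives
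\[
W_p(\tilde\mu,\mu)\le\|F\|_p\int_0^1(1-t)^{1/p-1}\dd t=p\|F\|_p .
\]
Finally, $|K_j|\lesssim s^{1-d}=ns$ and $\E|K_{j(X_1)}(x)|^2\lesssim nr_n^2$. By Rosenthal's inequality, $\E|F(x)|^p\lesssim r_n^p+s^{p-2}r_n^2\lesssim r_n^p$, uniformly in $x$.
\end{proof}

\end{document}
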